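# Unlinking and splitting an alternating link with one crossing change

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a non-split alternating link can be split, or unlinked, by one crossing change, then this can be done in every alternating diagram. This establishes Kohn's conjecture for all alternating links. We prove the same statement for crossing changes that lower the determinant and produce the Hopf link, a trefoil or the figure-eight knot. We also obtain an obstruction for arbitrary alternating targets. The results extend to all non-integer surgeries on the branched double cover.

## 1. Introduction

Links are unoriented, and Σ(L) is the branched double cover of L.

### Known results

Ozsváth and Szabó [OS1, Theorem 1.1] gave a necessary condition, in terms of the Goeritz form, for an alternating knot to have unknotting number one. Greene [G1] strengthened it to the changemaker obstruction, and McCoy proved that this obstruction is complete.

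**Theorem (McCoy [M1]).** *For a nontrivial alternating knot K the following are equivalent: K has unknotting number one; Σ(K) is half-integer surgery on a knot in S³; every alternating diagram of K has an unknotting crossing.*

McCoy also treated all non-integer surgeries on knots in S³ [M2].

Kohn's conjecture [K] concerns links as well as knots. It says that a link with unlinking number one has an unlinking crossing in a minimal diagram. For links with several components, the cases known to me are two-bridge links [K] and special alternating links whose unlinking number attains the signature bound (McCoy–Park [MP]).

Lackenby [La] gave an algorithm that detects splitting number one in a large class of links. Darcy–Sumners [DS] and Torisu [To] determined when two two-bridge links differ by a crossing change. Lee [Le] recently treated crossing changes of alternating knots that preserve the double cover. Those preserve the determinant, whereas the ones studied here lower it.

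### New results

**Theorem 1.** *Let D be any alternating diagram of a non-split link L.*

*(a) If one crossing change turns L into a split link, then so does changing some crossing of D. That crossing can be chosen to involve two distinct components if and only if the given one does.*

*(b) Let L′ be an unlink, the Hopf link, either trefoil, or the figure-eight knot, and suppose det L′ < det L. If one crossing change turns L into L′, then so does changing some crossing of D.*

**Corollary 2.** *An alternating link with unlinking number one has an unlinking crossing in every alternating diagram. Hence Kohn's conjecture holds for all alternating links.*

These follow from a theorem about surgery. A surgery has *distance q* if its slope has intersection number q with the meridian. By the Montesinos trick, a rational tangle replacement of distance q induces such a surgery on Σ(L). A crossing change has distance 2.

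A *visible q-move* in D replaces one crossing, regarded as the rational tangle 1, by a rational tangle −p/(q−p), where 0 < p < q and gcd(p,q) = 1. A visible 2-move is a crossing change in D. We colour all alternating diagrams black and white by the same convention.

**Theorem 3.** *Let D be a connected alternating diagram of L. Let Y′ be obtained from Σ(L) by a surgery of distance q ≥ 2 on a knot.*

*(a) If Y′ contains a non-separating sphere, then a visible q-move in D produces a split alternating link L″ with H₁(Σ(L″)) ≅ H₁(Y′). If this group is torsion-free, then L″ is an unlink.*

*(b) Suppose Y′ = Σ(L′), where det L′ < det L and L′ has a reduced connected alternating diagram D′. Suppose that D is reduced and that D′ has at most one more region of each colour than D. Then a visible q-move in D produces a link L″ with the same determinant and linking form as L′. For fixed L′, this conclusion holds for all but finitely many L without the hypothesis on regions.*

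*(c) Suppose Y′ = Σ(L′), where det L′ < det L and L′ is the unknot, the Hopf link, either trefoil, or the figure-eight knot. Then a visible q-move in D produces L′.*

The case where L′ is the unknot is McCoy's, although our proof is independent of his. Apart from that case and the special cases listed above, the results are to my knowledge new. In (b), I do not prove that L″ = L′.

In (b), "one more region" cannot be weakened to "two more". The pretzel knots P(−2,3,−1) and P(−2,3,1) are 5₂ and 5₁ up to mirroring, with determinants 7 and 5. Every crossing change in the reduced alternating diagram of 5₂ gives determinant 1 or 3.

### Method

We use no changemaker lattices. Floer homology gives a property of the intersection form that we call *gaplessness* (§3). Second differences of correction terms then locate a crossing (§4). Finally, gaplessness forces the changed diagram to simplify (§5).

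Several ingredients are borrowed. Gaplessness is modelled on Némethi's graded roots [Ne]. The use of twisted coefficients follows [RR, NV]. Lemma 5 builds on the description of short vectors in graph lattices in [BHN, G2]. The exchange argument in Lemma 7 is standard in discrete convexity [Mu]. The simplifying move in Proposition 8 is Tsukamoto's untongue/untwirl move [Ts], also used in [M1].

## 2. Conventions and quoted results

### Weights

Let Q be an integral symmetric bilinear form on a free abelian group Λ of finite rank, and write Q(x) = Q(x,x). A *weight* is a function F: Λ → ℤ such that F − Q/2 is affine. Equivalently, F = (Q+χ)/2 + c, with χ a characteristic covector and c ∈ ℤ. Every weight satisfies

$$F(x+z)+F(x-z)-2F(x)=Q(z).\tag{1}$$

**Definition.** A homomorphism t: Λ → ℤ is *gapless* if it maps every sublevel set {F ≤ c} of every weight F onto a set of consecutive integers, possibly empty or infinite.

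We will use the following observation.

(∗) *If Q = Q₁ ⊕ Q₂ with Q₂ positive definite, and t is gapless and vanishes on the second summand, then t is gapless for Q₁.*

To see this, add to a given weight for Q₁ a weight for Q₂ with minimum 0.

### Graphs

A signed plane graph Γ = (V,E) is the Tait graph of a diagram of a link L(Γ). A disconnected graph gives a split union. Put Λ(Γ) = ℤ^V/ℤ(1,…,1). For an oriented edge f, let f(x) be the value of x at its head minus the value at its tail. The Goeritz form is

$$Q_\Gamma(x)=\sum_{f\in E}\operatorname{sign}(f)\,f(x)^2 .$$

It presents H₁(Σ(L(Γ))) and, when nondegenerate, the linking form [GL]. We write 1_S for the indicator function of S ⊂ V.

Call Γ *positive* if all its signs are +. Each connected alternating diagram has a positive Tait graph, whose vertices we take to be the white regions. The positive Tait graph of the mirror diagram is the planar dual.

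We use the standard translations of diagram moves.

- Removing a nugatory crossing deletes a loop or contracts a bridge.
- A flype moves an edge past a two-terminal subnetwork in series or in parallel with it. It preserves Q_Γ together with the edge functionals, up to isomorphism and signs.
- A flype followed by a Reidemeister II move deletes two parallel edges of opposite sign.
- A Reidemeister III move replaces a trivalent vertex, whose edges do not all have the same sign, by a triangle. Each side has the sign opposite to that of the edge of the star facing it.

### Floer homology

Coefficients are in 𝔽 = ℤ/2. Call a four-manifold X *sharp* if it is simply connected and negative definite, ∂X is an L-space, and

$$d(\partial X,\mathfrak s)=\max\{(c_1(\mathfrak u)^2+b_2(X))/4:\ \mathfrak u|_{\partial X}=\mathfrak s\}\quad\text{for all }\mathfrak s .$$

**(F1)** If G is a connected positive plane graph, then Σ(L(G)) bounds a sharp manifold X_G with intersection form −Q_G [OS2, §3]. This fixes our sign convention for crossings. Linear plumbings with weights at most −2 are sharp [OS4], and boundary connected sums of sharp manifolds are sharp.

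**(F2)** If Z is simply connected and negative definite, then (c₁(𝔲)² + b₂(Z))/4 ≡ d(∂Z, 𝔲|∂Z) mod 2 [OS5, §9].

**(F3)** (Mapping cone: [OS3, §6]; see [HL, §1.1] for the gradings.) Let W be a negative definite 2-handle cobordism between rational homology spheres Y and Y′, and fix 𝔰′ ∈ Spinᶜ(Y′). The extensions of 𝔰′ to W form a sequence 𝔱_j, j ∈ ℤ, whose consecutive terms differ by the Poincaré dual of the core. Then HF⁺(Y′,𝔰′) is the graded homology of the cone of a degree −1 map ⊕A_j → ⊕B_j. Here B_j is CF⁺(Y,𝔱_j|Y), shifted up by (c₁(𝔱_j)²+1)/4. The components of the map are U-equivariant chain maps A_j → B_j and A_j → B_{j+1}, which are isomorphisms on homology in all large degrees.

**(F4)** Let three fillings of a manifold M with torus boundary form a surgery triad, and let η ⊂ M be a closed curve. There is a U-equivariant exact triangle for HF⁺ with Novikov coefficients twisted by PD[η] [AP]. For a rational homology sphere, the twisted group is HF⁺ tensored with the Novikov field. The twisted group vanishes if the filling contains a sphere having nonzero intersection number with η [Ni, Lemma 2.1].

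## 3. Floer homology gives gaplessness

**Proposition 4.** *Let Z be obtained from a sharp manifold X by attaching one 2-handle. Suppose its intersection form −N is negative semidefinite. Let t: H₂(Z) → H₂(Z,X) = ℤ be the natural map. If ∂Z is an L-space, or contains a non-separating sphere, then t is gapless for N.*

*Proof.* The map t is surjective with kernel H₂(X). Put Y = ∂X and let W be the 2-handle cobordism.

*The L-space case.* Here N is definite. Let F = (N+χ)/2 be a weight, and choose 𝔲 ∈ Spinᶜ(Z) with c₁(𝔲) = −χ. Then

$$c_1(\mathfrak u+\mathrm{PD}\,z)^2=c_1(\mathfrak u)^2-8F(z).$$

All the structures 𝔲 + PD z restrict to the same 𝔰′ on ∂Z. Those with t(z) = j restrict to a single structure 𝔱_j on W. Their restrictions to X are all the extensions of 𝔱_j|Y. Since X is sharp,

$$h(j):=d(Y,\mathfrak t_j|_Y)+\frac{c_1(\mathfrak t_j)^2+1}{4}=\frac{c_1(\mathfrak u)^2+b_2(Z)}{4}-2\min_{t(z)=j}F(z).$$

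By (F2), h(j) ≡ d(∂Z,𝔰′) mod 2. In (F3), the homology of B_j is a single tower with lowest degree h(j). The maps A_j → B_j and A_j → B_{j+1} are therefore each surjective on homology.

Suppose the image of a sublevel set of F has a gap. Then there are j₁ < j₀ < j₂ with h(j₁) > k and h(j₂) > k, where k = h(j₀). Choose j₁ and j₂ as close to j₀ as possible. Then H_k(B_j) = 𝔽 for j₁ < j < j₂, and H_k(B_j) = 0 for j = j₁, j₂.

By surjectivity, H_{k+1}(A_j) ≠ 0 for j₁ ≤ j < j₂. These j₂ − j₁ nonzero spaces map into a space of dimension j₂ − j₁ − 1. The resulting kernel shows that HF⁺(∂Z,𝔰′) is nonzero in degree k+1. For an L-space, that degree has the wrong parity.

*The case of a non-separating sphere.* Now the framing of the handle is the rational longitude of the attaching knot. Let Y_n be the result of −1/n surgery with respect to this framing, with Y₀ = Y. The manifolds Y_n, Y_{n+1} and ∂Z form a triad. Apply (F4) with η dual to the sphere. It shows that U is surjective on HF⁺(Y_{n+1}) if it is surjective on HF⁺(Y_n). So every Y_n is an L-space.

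Lower the framing of the handle by one, and add a chain of n−1 unknots with framing −2, starting with a meridian of the attaching knot. The resulting manifold has boundary Y_n. By (F1), it too is a sharp manifold with one 2-handle attached. The negative of its intersection form is the positive definite form

$$N(z)+s_1^2+\dots+s_n^2\quad\text{on}\quad\{(z,s)\in H_2(Z)\oplus\mathbb Z^n:\ s_1+\dots+s_n=t(z)\}.$$

By the first case, t is gapless for this form.

Given a weight F for N, define the weight

$$F_n(z,s)=F(z)+\sum_i s_i\big(s_i+(-1)^i\big)/2 .$$

Then F_n(z,s) ≥ F(z). If n ≥ 2|t(z)|, equality holds for some allowed s. Now suppose F(z₁), F(z₂) ≤ c and t(z₁) < j < t(z₂). For large n, gaplessness gives (z,s) with t(z) = j and F(z) ≤ F_n(z,s) ≤ c. ∎

## 4. Finding the crossing

Let G be a connected positive plane graph with oriented edge set E. The map x ↦ (f(x))_{f∈E} identifies (Λ(G),Q_G) with the *cut lattice* C ⊂ ℤ^E. Its orthogonal complement C′ is the lattice of integer flows, which is the cut lattice of the planar dual.

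Let π and π′ be the orthogonal projections to C⊗ℝ and C′⊗ℝ. Since C is primitive, every homomorphism C → ℤ has the form x ↦ x·y with y ∈ ℤ^E. Put

$$\rho(\xi)=\operatorname{dist}(\xi,C)^2\quad(\xi\in C\otimes\mathbb R),\qquad \mathcal P=\pi\big((\mathbb Z+\tfrac12)^E\big).$$

Define ρ′ in the same way for C′.

**Lemma 5.** *Let y ∈ ℤ^E have minimal norm in its coset modulo C ⊕ C′, and put g = πy. As ξ ranges over 𝒫, the second difference*

$$\rho(\xi+g)+\rho(\xi-g)-2\rho(\xi)$$

*takes both of the values 2|πy|² and −2|π′y|².*

*Proof.* Call ξ *short* if ρ(ξ) = |ξ|², that is, if 2|ξ·x| ≤ |x|² for all x ∈ C. Short vectors form a convex set. The projection of any w ∈ {±½}^E is short, since |w−x| ≥ |w| for every x ∈ ℤ^E. By the choice of y, the vector πy is short for C and π′y is short for C′.

We use Hoffman's circulation theorem [S, Chapter 11] in the following form. Let w ∈ ℝ^E and k > 0, with w_f ± k ∈ ℤ for all f. Suppose |w·x| ≤ k|x|² for every x ∈ C that is the image of some 1_S. Then some element of w + C′ lies in [−k,k]^E.

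Apply this to w = 2y and k = 1. We obtain a vector in {0,±1}^E with projection 2g. Write it as w₊ − w₋ with w_± ∈ {±½}^E, and put ξ = π(w₋+y) ∈ 𝒫. The vectors ξ ± g = πw_± are short, and hence so is their midpoint ξ. The second difference at ξ is therefore 2|g|².

Next we show that

$$\rho(\pi w)+\rho'(\pi' w)=|E|/4\qquad\text{for all }w\in(\mathbb Z+\tfrac12)^E.\tag{2}$$

The left side depends only on w modulo C ⊕ C′. Adding an element of C makes πw short. Hoffman's theorem with k = ½ then moves w into {±½}^E. Both projections are now short, and (2) follows.

By the first part applied to the planar dual, the second difference of ρ′ along π′y equals 2|π′y|² at some point π′w with w ∈ (ℤ+½)^E. Applying (2) to w and w ± y gives the second value. ∎

**Proposition 6.** *Let N be an integral form on C ⊕ ℤν that extends the form on C. Suppose N(ν,x) = y·x for x ∈ C, where y ∈ ℤ^E has minimal norm modulo C ⊕ C′. Suppose the coefficient t of ν is gapless, and that some z has t(z) ≠ 0 and N(z) ≤ 1. Then*

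$$N(\nu)\le 1\qquad\text{and}\qquad |y|^2\le N(\nu)+1 .$$

*Proof.* For a weight F, put φ(j) = min{F(x) : t(x) = j} and Δ = φ(1) + φ(−1) − 2φ(0). We claim that −1 ≤ Δ ≤ 1. Adding an integer multiple of t to F does not change Δ.

If Δ ≤ −2, arrange that φ(1) = φ(0) − 1. Then also φ(−1) ≤ φ(0) − 1, so there is a gap at 0.

If Δ ≥ 2, arrange that φ(1) = φ(0) + 1. Then also φ(−1) ≥ φ(0) + 1. By gaplessness, φ(j) ≥ φ(0) + 1 for all j ≠ 0. Take x with t(x) = 0 and F(x) = φ(0). Then (1) gives N(z) ≥ 2, a contradiction. This proves the claim.

Put g = πy and r = N(ν) − |g|², so that N(x+jν) = |x+jg|² + rj². For ξ ∈ 𝒫 and x ∈ C we have 2ξ·x ≡ |x|² mod 2. Hence, for a suitable c ∈ ℚ, the function

$$F(x+j\nu)=\tfrac12\big(|x+jg+\xi|^2+rj^2+cj-|\xi|^2\big)$$

is a weight. It has 2φ(j) = ρ(ξ+jg) + rj² + cj − |ξ|². By Lemma 5, Δ takes the values

$$r+|\pi y|^2=N(\nu)\qquad\text{and}\qquad r-|\pi' y|^2=N(\nu)-|y|^2 .$$

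The claim now gives both inequalities. ∎

## 5. Simplifying the diagram

Call a signed plane graph Γ *admissible* if:

- Γ is connected and has exactly one negative edge, with distinct ends u and v;
- Q_Γ is positive semidefinite;
- τ(x) = x_u − x_v is gapless.

Let H be the subgraph obtained by deleting the negative edge. Thus Q := Q_Γ = Q_H − τ².

**Lemma 7.** *Let Γ be admissible.*

*(i) For any vertices a and b, the functional x_a − x_b is gapless.*

*(ii) The distance from u to v in H is at most 2.*

*(iii) If H contains three edge-disjoint paths from v to u, then Q(z) ≥ 2 whenever τ(z) ≠ 0.*

*Proof.* (i) Let Ω be a sublevel set of a weight F. Call two points adjacent if they differ by some 1_S. This relation is symmetric, since −1_S = 1_{V∖S} in Λ(Γ). The functional x_a − x_b changes by at most one between adjacent points, so it suffices to show that Ω is connected. Since τ(Ω) has no gaps, it suffices to connect x, x′ ∈ Ω when z = x′ − x satisfies |τ(z)| ≤ 1.

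We induct on max z − min z. If z is not constant, let S be the set where it is maximal. For any two vertices, the differences of 1_S and of z − 1_S between them have nonnegative product. It follows that Q_H(1_S, z−1_S) ≥ 0. Because |τ(z)| ≤ 1, it also follows that τ(1_S)τ(z−1_S) = 0 and |τ(z−1_S)| ≤ 1. Therefore

$$F(x+1_S)+F(x'-1_S)-F(x)-F(x')=-Q(1_S,z-1_S)\le0 .$$

So x + 1_S or x′ − 1_S lies in Ω. Replacing x or x′ by that point replaces z by z − 1_S, and the induction applies.

(ii) Suppose the distance is at least 3, possibly infinite. Let x_w = min(dist_H(v,w), 3). Orient H so that f(x) ∈ {0,1} for every edge f. Consider the weight

$$F(z)=\sum_{f\in H}\frac{f(z)(f(z)-1)}2-\frac{\tau(z)(\tau(z)-3)}2 .$$

It vanishes at 0 and at x, where τ equals 0 and 3. It is at least 1 wherever τ = 1. This is a gap.

(iii) Orient H so that the three paths run from v to u, and consider the weight

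$$F(z)=\sum_{f\in H}\frac{f(z)(f(z)+1)}2-\frac{\tau(z)(\tau(z)+3)}2 .$$

The sum is at least max(0, 3τ(z)). So F ≥ 1 wherever τ = ±1, while F(0) = 0. By gaplessness, F ≥ 1 wherever τ ≠ 0. For such z, Q(z) = F(z) + F(−z) ≥ 2. ∎

Call a connected signed plane graph *terminal* if:

- it has exactly one negative edge uv, and no positive edge joins u to v;
- three edge-disjoint positive paths join u to v;
- its form is at least 2 on every z with z_u ≠ z_v.

The form of a terminal graph is positive definite, because its positive edges form a connected spanning subgraph.

**Proposition 8.** *If Γ is admissible, there is a positive or terminal graph Γ′ with L(Γ′) = L(Γ) and Q_Γ ≅ Q_{Γ′} ⊕ ℤ^k for some k ≥ 0. In the positive case Γ′ may be disconnected.*

*Proof.* We induct on the number of edges.

*Several blocks.* Count loops and bridges as blocks. Suppose Γ has more than one block, and let B be the block containing the negative edge. The form Q_Γ is the orthogonal sum of the forms of the blocks, so B is admissible by (∗). Induction gives a graph B′ for B.

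The link L(Γ) is obtained from L(B) by connected sums with the links of connected positive graphs. Shrink these summands and carry them along the isotopy from L(B) to L(B′). This shows that we may take Γ′ to be B′ with the same positive graphs attached at vertices.

*One block.* If a positive edge joins u to v, cancel it against the negative edge. The result is positive and has the same form.

Otherwise Lemma 7(ii) gives a path u, a, v in H. If H has three edge-disjoint paths from v to u, then Γ is terminal by Lemma 7(iii).

In the remaining case, Menger's theorem gives a set S containing u but not v, with at most two edges of H leaving it. Exchanging u with v and S with its complement if necessary, we may assume a ∉ S. Then ua leaves S. If it were the only such edge of H, we would have Q(1_S) = 0 and Q(1_S, 1_{\{v\}}) = 1, contradicting semidefiniteness. So exactly one other edge f of H leaves S.

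If S ≠ {u}, the end of f in S is not u, since u is not a cut vertex. The subgraph on S is then a two-terminal network in series with f, and we flype f past it. Thus we may assume that u is trivalent. Its edges are the negative edge uv and positive edges ua and ub, where b ≠ v and possibly b = a. The positive edge av is still present.

Perform a Reidemeister III move at u. This creates a positive edge ab and negative edges av and bv. Cancel the two edges av of opposite sign. The resulting graph Γ₁ represents the same link, is connected, and has two fewer edges. Its only negative edge is bv. The identity

$$\begin{aligned}&(x_u-x_a)^2+(x_u-x_b)^2-(x_u-x_v)^2+(x_a-x_v)^2\\&\qquad=(x_a-x_b)^2-(x_b-x_v)^2+(x_u+x_v-x_a-x_b)^2\end{aligned}$$

gives Q_Γ ≅ Q_{Γ₁} ⊕ ℤ, where projection to the first summand forgets x_u.

By Lemma 7(i), x_b − x_v is gapless for Q_Γ. By (∗), it is gapless for Q_{Γ₁}. So Γ₁ is admissible, and the induction applies. ∎

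## 6. Proof of Theorem 3

Removing a nugatory crossing turns part of the diagram over, and rational tangles are invariant under such flips. So we may assume that D is reduced.

### Step 1. The four-manifold

Let κ ⊂ Σ(L) be the surgery curve. Choose the framing ℓ for which the surgery coefficient is p/q with 0 < p < q. Put

$$r=-\operatorname{lk}(\kappa,\ell)-p/q\in\mathbb Q .$$

Mirroring L, and reversing the orientation of Y′, changes the sign of r. It does not affect the truth of the theorem, so we assume r ≥ 0. Let G be the positive Tait graph of D.

Write q/p = a₁ − 1/(a₂ − ⋯ − 1/a_m) with all a_i ≥ 2, and let P be the linear plumbing with weights −a_i. Form Z from X_G ♮ P by attaching a 2-handle along κ with framing ℓ, so that the first unknot of the chain is a meridian of κ. Then ∂Z = Y′. Let −N be the intersection form of Z, and let t be as in Proposition 4.

Let J be the plane graph consisting of a path w₁, …, w_m and a further vertex w₀, joined to each w_i by enough edges to give w_i degree a_i. Then P has form −Q_J, and det Q_J = q. There is an edge e₀ from w₀ to w₁, and |πe₀|² = p/q. The kernel of t is the cut lattice C of the one-point union G ∨ J. This graph has no bridges, so C has no vectors of norm one.

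Choose ν with t(ν) = 1, represented in the union of X_G and the new handle. With suitable orientations, N(ν,x) = (y_G+e₀)·x for x ∈ C, where y_G ∈ ℤ^{E(G)}. We may change ν by a cut of G, and we may change y_G by a flow. So we can give y_G minimal norm modulo the cuts and flows of G. The vector e₀ also has minimal norm in its coset, since |πe₀|² ∉ ℤ shows that the coset is nonzero. Thus y = y_G + e₀ is as in Proposition 6.

We have N(ν) = |πy_G|² − lk(κ,ℓ), and so

$$N(\nu)=|\pi y_G|^2+p/q+r,\qquad \det N=rq\det L.\tag{3}$$

The component of ν orthogonal to C has norm r, so N is positive semidefinite. In all three parts of the theorem, t is gapless by Proposition 4. Moreover det N < det L, so r < 1/q.

### Step 2. A vector z with t(z) ≠ 0 and N(z) ≤ 1

In case (a), N is degenerate, and any nonzero null vector will do.

In cases (b) and (c), let G′ be the positive Tait graph of a reduced alternating diagram D′ of L′. Let c′ be its number of edges and G* its planar dual. In case (c), G′ has at most three vertices, while G has at least two because det L > 1. So in both cases

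$$|V(G')|\le |V(G)|+1 .\tag{4}$$

The manifold X_{G*} has boundary −Y′. By Donaldson's theorem [Do], the closed manifold Z ∪ X_{G*} has form −ℤⁿ, where n = rk N + |V(G*)| − 1. The quotient ℤⁿ/H₂(Z) embeds in the torsion-free group H²(X_{G*}). Hence N is the full orthogonal complement of Λ(G*) in ℤⁿ.

The vertex vectors of Λ(G*) sum to zero, and their norms sum to 2c′. Any coordinate that is nonzero on one of them is nonzero on at least two. So they involve at most c′ coordinates, and the remaining unit vectors lie in N. Since c′ = |V(G′)| + |V(G*)| − 2, we obtain

$$N\cong N_0\oplus\mathbb Z^k\qquad\text{with}\qquad \operatorname{rk}N_0\le |V(G')|-1 .\tag{5}$$

Now rk N = |V(G)| + m ≥ |V(G)| + 1, so (4) gives k ≥ 1. A unit vector z cannot lie in C, so t(z) ≠ 0.

We now show that, for fixed L′, a unit vector exists for all but finitely many L even without (4). The derivation of (5) did not use (4). So if N has no unit vector, it has determinant det L′ and rank at most c′. There are finitely many such lattices.

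Each has finitely many gapless functionals. Indeed, fix a finite sublevel set Ω containing 0 and a basis. A gapless functional has absolute value less than |Ω| on that basis. Hence det(ker t) = q det L is bounded. Only finitely many non-split alternating links have bounded determinant, since the determinant is at least the crossing number [Cr].

### Step 3. The visible move

By Proposition 6, N(ν) ≤ 1 and |y_G|² ≤ N(ν). By (3), N(ν) > 0, so N(ν) = 1. If y_G = 0, then (3) gives r = 1 − p/q ≥ 1/q, which is false. So y_G is a single suitably oriented edge e of G, and

$$N(x+j\nu)=|x|^2+2j\big(e(x)+e_0(x)\big)+j^2 .$$

Draw J next to e, with w₀ identified with the tail u of e. Add a new vertex v, move the tails of e and e₀ from u to v, and join u to v by a negative edge. Call the resulting plane graph Γ. With j = x_u − x_v, its form is

$$|x|^2-e(x)^2-e_0(x)^2+(e(x)+j)^2+(e_0(x)+j)^2-j^2=N(x+j\nu).$$

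Thus (Q_Γ, τ) ≅ (N, t), and Γ is admissible.

The graph Γ is G with e replaced by a two-terminal network. This network is built from one edge by adding edges one at a time in series or in parallel. It therefore represents a rational tangle, whose fraction is its electrical conductance when each edge has conductance equal to its sign.

The conductance of J between w₀ and w₁ is q/p. Delete e₀, then add a positive edge in series, a negative edge in parallel, and a positive edge in series. The successive conductances are

$$\frac{q-p}{p},\qquad\frac{q-p}{q},\qquad-\frac pq,\qquad-\frac{p}{q-p}.$$

So L″ = L(Γ) is obtained from D by a visible q-move.

Since Q_Γ ≅ N, the manifolds Σ(L″) and Y′ have the same first homology and, when it is finite, the same linking form. This proves (b).

### Step 4. Identifying L″

Let Γ′ be given by Proposition 8.

In case (a), Q_{Γ′} is degenerate. So Γ′ is not terminal, and it must be positive and disconnected. Thus L″ is split and alternating. If H₁(Y′) is torsion-free, the form of each component of Γ′ has determinant one. By the matrix-tree theorem each component is then a tree with loops, and represents the unknot. This proves (a).

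In case (c), Γ′ is connected because its form is nondegenerate. Delete its loops and contract its bridges. Then Q_{Γ′} has no unit vector: such a vector would be constant across the negative edge, if there is one, and would determine a bridge. The span of the unit vectors of a definite lattice is a canonical summand. So (5) gives |V(Γ′)| ≤ |V(G′)| ≤ 3. Also det Q_{Γ′} ∈ {1,2,3,5}.

Suppose Γ′ is positive. With at most two vertices, it represents the unknot or a (2,n) torus link. With three vertices and edge multiplicities m₁, m₂, m₃, its determinant is m₁m₂ + m₂m₃ + m₃m₁. No m_i vanishes, since otherwise the absence of bridges would make the determinant composite. So the multiplicities are (1,1,1) or (1,1,2), giving a trefoil or the figure-eight knot.

Suppose Γ′ is terminal. Then it is a triangle with one negative edge and two bundles of positive edges. Up to mirroring it represents a pretzel link P(m₁,m₂,−1), which is a two-bridge link.

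Thus L″ is the unknot or a two-bridge link of determinant 2, 3 or 5. Determinant 2 gives the Hopf link. Determinant 3 gives the two trefoils, which have the distinct linking forms ⟨1/3⟩ and ⟨−1/3⟩. Determinant 5 gives the (2,±5) torus knots, with form ⟨1/5⟩, and the figure-eight knot, with the different form ⟨2/5⟩. Since L″ has the linking form of L′, we conclude that L″ = L′. ∎

## 7. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Apply Theorem 3(a) or (c) with q = 2. The double cover of a split link contains a non-separating sphere, and that of an unlink has torsion-free homology. Only the last sentence of Theorem 1(a) remains.

The framing ℓ in Step 1 has distance one from both filling slopes. So ℓ-surgery on κ gives Σ(L₀), where L₀ is a smoothing of the given crossing. Its first homology is presented by the restriction of N to the span of ν and the cuts of G. That restriction is

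$$Q_{G-e}(x)+(e(x)+j)^2 .$$

Hence H₁(Σ(L₀)) ≅ H₁(Σ(L(G−e))).

A link has 1 + dim H₁(Σ;𝔽) components. So L₀ has as many components as the smoothing L(G−e) of D. A smoothing lowers the number of components exactly when the crossing involves two distinct components. The two crossings therefore have the same type. ∎

*Proof of Corollary 2.* If L is non-split, apply Theorem 1(b). The determinant hypothesis holds because a non-split alternating link has positive determinant, and a nontrivial alternating knot has determinant greater than one.

In general, the connected pieces of an alternating diagram express L as a split union of non-split alternating links L_i. An unlinking crossing change cannot involve two different L_i, since it would create a nonzero linking number. So it involves a single L_i. Passing to sublinks shows that the other pieces are unknots and that L_i has unlinking number one. Now apply the non-split case to L_i.

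Reduced alternating diagrams are minimal, by the Kauffman–Murasugi–Thistlethwaite theorem, so Kohn's conjecture follows for alternating links. ∎
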